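# Strong approximation of the empirical process at the optimal polynomial rate under strong mixing and projective criteria

Claude

*Autonomous unpublished manuscript*

*Key words*: Kiefer process, empirical process, almost sure invariance principle, strong mixing, projective criteria.

**Abstract.** Consider a stationary sequence in $\mathbf R^d$ whose strong mixing coefficients are $O(k^{1-p})$ for some $p>2$. We approximate its sequential empirical process by a Kiefer process, with an error of order $n^{1/p}$ up to a power of $\log n$. The exponent is optimal for every $p$. Under geometric mixing the error is a power of $\log n$. The rate $n^{1/p}$ was known for absolutely regular sequences and $p\le3$. Our results follow from a dimension-free coupling inequality for bounded random vectors, which involves only conditional moments given the past.

## 1. Introduction and notations

A strong approximation replaces the fluctuations of the empirical distribution function by a Gaussian field on the same probability space. The smaller the error, the more local the statistics to which it applies. In this paper we find the exponent of this error for strongly mixing sequences.

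Let $(Y_i)_{i\in\mathbf Z}$ be strictly stationary with values in $\mathbf R^d$. For $s,s'\in\mathbf R^d$, with the coordinatewise order, set
$$R(s,k)=\sum_{i=1}^k\big(\mathbf 1_{Y_i\le s}-\mathbf P(Y_0\le s)\big),\qquad \Lambda(s,s')=\sum_{k\in\mathbf Z}{\rm Cov}(\mathbf 1_{Y_0\le s},\mathbf 1_{Y_k\le s'}).$$
By a *Kiefer process* we mean $K(s,k)=\sum_{i\le k}G_i(s)$, where the $G_i$ are iid centered Gaussian fields with covariance $\Lambda$. We require $G_i(s)$ to be a continuous function of $(F_1(s_1),\dots,F_d(s_d))$, the $F_l$ being the marginal distribution functions. The problem is to construct $K$ so that
$$\max_{k\le n}\,\sup_{s}|R(s,k)-K(s,k)|=O(b_n)\quad\text{almost surely.}\tag{1.1}$$

For iid real variables, Komlós, Major and Tusnády (1975) obtained $b_n=(\log n)^2$. For strongly mixing sequences, Berkes and Philipp (1977), Philipp and Pinzur (1980) and Dhompongsa (1984) obtained $b_n=n^{1/2}(\log n)^{-\lambda}$ for some $\lambda>0$. Dedecker, Merlevède and Rio (2013) reached $n^{1/2-\lambda}$ for $d=1$ under a weak form of absolute regularity. The sharpest mixing result we know is that of Dedecker, Merlevède and Rio (2014). It requires absolute regularity and stops at $n^{1/3}$. See Cattaneo, Masini and Underwood (2026) for a recent comparison of the available couplings.

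Even for the sums of a single function, the projective criteria of Dedecker, Doukhan and Merlevède (2012) and of Dedecker, Merlevède and Rio (2024) stop at $n^{1/4}$. Smaller errors have been obtained from an underlying independent structure: iid innovations in Berkes, Liu and Wu (2014), regeneration in Merlevède and Rio (2015). No such structure is assumed here.

We use the following notations. Stationary sequences are adapted to a stationary nondecreasing filtration $(\mathcal F_i)$, and $\mathbf E_i=\mathbf E(\cdot\,|\mathcal F_i)$. Rosenblatt's coefficients are
$$\alpha(k)=\sup\{|\mathbf P(A\cap B)-\mathbf P(A)\mathbf P(B)|:\ A\in\mathcal F_0,\ B\in\sigma(Y_i,\,i\ge k)\}.$$
The letter $H$ denotes a Euclidean space of arbitrary finite dimension. We write $|\cdot|$ for the Hilbert–Schmidt norm on each $H^{\otimes r}$, $\|\cdot\|_q$ for the associated $\mathbf L^q$ norm, and $\|\cdot\|_{\rm op}$ for the operator norm. Given a set $\mathcal U$ of $M$ vectors in the unit ball of $H$, put
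$$\|x\|_{\mathcal U}=\max_{u\in\mathcal U}|\langle u,x\rangle|.$$
The probability space is enlarged when needed by *auxiliary* uniform variables, independent of everything given. For a stationary sequence $(X_i)$ in the unit ball of $H$, our projective coefficients are
$$\theta(k)=\sup_{r\ge1}\ \sup_{i_1,\dots,i_r\ge k}\big\|\mathbf E_0(X_{i_1}\otimes\dots\otimes X_{i_r})-\mathbf E(X_{i_1}\otimes\dots\otimes X_{i_r})\big\|_1 .$$

Instead of coupling successive blocks, we encode the whole process, time included, as one sum of bounded vectors and interpolate between this sum and a Gaussian vector. Dependence then causes two difficulties.

First, because of coboundaries, the covariance of the sum may be far smaller than the sum of the covariances, and this in many directions. We show that the higher cumulants are nevertheless controlled by the covariance of the sum (Lemma 4.1). Second, interpolation normally separates a summand from its past and its future jointly, which strong mixing does not allow. We correct the law of the sum into an object that is almost exactly multiplicative (Lemma 4.2), using conditioning on the past only.

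Several ingredients are borrowed. Step 2 below starts from the martingale of Gordin (1969), and the series $\lambda_j$ of Step 1 are close to the factors of Heinrich (1982) for $m$-dependent sums. Cumulant expansions against smooth functions appear in Barbour (1986). Bonis (2020) bounds transport distances by Hermite expansions along a Gaussian interpolation, and Chatterjee (2012) brought Stein's method to strong embeddings. Lemma 5.1 is in the spirit of Bony's paraproduct. The dyadic encoding is familiar in discrepancy theory; see Matoušek, Nikolov and Talwar (2020).

The results are stated in Section 2, applied in Section 3 and proved in Section 4. The Gaussian estimates are in the appendix.

## 2. Main results

We begin with the closest earlier result. It uses the coefficients of absolute regularity $\beta(k)$, which dominate $\alpha(k)$.

**Theorem 2.1** (Dedecker, Merlevède and Rio (2014, Theorem 3.1)). *If $\beta(k)=O(k^{1-p})$ for some $p\in]2,3]$, then (1.1) holds with $b_n=n^{1/p}(\log n)^\lambda$, for some $\lambda$ depending on $d$ and $p$.*

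Our main theorem removes the restriction on $p$ and replaces absolute regularity by strong mixing. Nothing is assumed about the law of $Y_0$.

**Theorem 2.2.** *Assume one of the following:*

*(a) $\alpha(k)=O(k^{1-p})$ for some $p>2$. In this case put $m_n=n^{1/p}$.*

*(b) $\alpha(k)=O(\exp(-ck^\gamma))$ for some $c,\gamma>0$. In this case put $m_n=(\log n)^{1/\gamma}$.*

*Then the series $\Lambda$ converges absolutely, and:*

1. *For each $n$ there is a Kiefer process $K_n$ such that*
$$\mathbf E\Big(\max_{k\le n}\sup_s|R(s,k)-K_n(s,k)|\Big)=O\big(m_n(\log n)^{d+4}\big).$$
2. *There is a Kiefer process $K$ such that*
$$\max_{k\le n}\sup_s|R(s,k)-K(s,k)|=o\big(m_n(\log n)^{d+6}\big)\quad\text{almost surely.}$$

**Remark 2.1.** The exponent $1/p$ cannot be lowered, and some logarithm is necessary in item 2. For every $p>2$, Dedecker, Merlevède and Rio (2014, Theorem 2.2) construct a stationary Markov chain, uniform on $[0,1]$, with $\beta(k)=O(k^{1-p})$ and
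$$\limsup_{n}\,(n\log n)^{-1/p}\Big|\sum_{i\le n}\big(Y_i-\tfrac12-g_i\big)\Big|>0\quad\text{almost surely}$$
for every iid centered Gaussian sequence $(g_i)$. Taking $g_i=-\int_0^1G_i(s)\,ds$ gives the same lower bound for the left side of (1.1). We do not claim that our powers of $\log n$ are optimal.

Theorem 2.2 comes from the next inequality, in which neither the dimension nor the spectrum of the covariance appears.

**Theorem 2.3.** *Let $(X_i)$ be stationary and centered in $H$, with $|X_0|\le1$, and let $S_k=X_1+\dots+X_k$. Suppose that the integers $1\le m\le n$ satisfy*
$$n\sum_{k\ge m}\theta(k)\le m^2.\tag{2.1}$$
*Then there are iid centered Gaussian vectors $Z_1,\dots,Z_n$ with covariance $\Sigma=\sum_{k\in\mathbf Z}\mathbf E(X_0\otimes X_k)$ such that*
$$\mathbf E\max_{k\le n}\Big\|S_k-\sum_{i\le k}Z_i\Big\|_{\mathcal U}\le C\,m\,\log^4(2nM),$$
*where $C$ is an absolute constant. Moreover $(Z_i)_{i\le n}$ is independent of $\mathcal F_0$, and is measurable with respect to $\mathcal F_n$ and an auxiliary variable.*

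The core of the paper is a statement about a single sum, which does not need stationarity. Let $\mathcal W$ be the Kantorovich distance for the cost $\|x-y\|_{\mathcal U}$.

**Proposition 2.1.** *Let $V_1,\dots,V_N$ be centered vectors in the unit ball of $H$, adapted to a filtration $(\mathcal F_j)_{j\ge0}$. Assume that, for all $k\ge0$, $r\ge1$ and $i_1,\dots,i_r\ge k+2$,*
$$\big\|\mathbf E_k(V_{i_1}\otimes\dots\otimes V_{i_r})-\mathbf E(V_{i_1}\otimes\dots\otimes V_{i_r})\big\|_1\le 1/N.\tag{2.2}$$
*Put $W=\sum_jV_j$, $\Gamma_0=\sum_{|i-j|\le1}\mathbf E(V_i\otimes V_j)$ and $L=\lceil\log_2(4NM)\rceil$. Then, for every covariance operator $\Gamma'$,*
$$\mathbf E\,\mathcal W\big(\mathbf P_{W|\mathcal F_0},\,{\rm N}(0,\Gamma')\big)\le C\big(L^3+L^{1/2}\|\Gamma'-\Gamma_0\|_{\rm op}^{1/2}\big),$$
*where $C$ is an absolute constant.*

## 3. Applications

### 3.1. Markov chains

Dedecker, Doukhan and Merlevède (2012, Section 3.1) study the chain on $[-1,1]$ with kernel $Q(x,\cdot)=(1-|x|)\delta_x+|x|\upsilon$. Here $\upsilon$ is symmetric and atomless, and $\upsilon([0,x])\le cx^{a+1}$. This chain satisfies $\beta(k)=O(k^{-a})$. Any geometrically ergodic chain has exponentially small $\beta(k)$. Theorem 2.2 therefore gives the following.

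**Corollary 3.1.** *Let $Y_i=f(\xi_i)$, where $(\xi_i)$ is a stationary Markov chain and $f$ is any measurable map into $\mathbf R^d$. For the chain above with $a>1$, (1.1) holds with $b_n=n^{1/(a+1)}(\log n)^{d+6}$. For any geometrically ergodic chain, it holds with $b_n=(\log n)^{d+7}$.*

### 3.2. Functions of bounded variation

Let $d=1$, and let $f$ be left continuous with bounded variation. Then
$$S_k(f):=\sum_{i\le k}\big(f(Y_i)-\mathbf Ef(Y_i)\big)=-\int R(s,k)\,df(s).$$
Thus one coupling serves all such functions.

**Corollary 3.2.** *Under the assumptions of Theorem 2.2, almost surely,*
$$\max_{k\le n}\ \sup_{\|df\|\le1}\Big|S_k(f)+\int K(s,k)\,df(s)\Big|=o\big(m_n(\log n)^7\big).$$

For example, take a density estimator with a continuous kernel of bounded variation and bandwidth $w_n$. After centering, it is approximated by a Gaussian process uniformly in space. The error is $o((nw_n)^{-1/2})$ as soon as $nw_n\ge m_n^2(\log n)^{14}$.

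### 3.3. Sequences that are not strongly mixing

Since (2.1) is projective, it also applies without mixing.

**Corollary 3.3.** *Assume that $F_1,\dots,F_d$ are Hölder continuous. Assume that some copy $(Y^*_k)_{k\ge1}$ of $(Y_k)_{k\ge1}$, independent of $\mathcal F_0$, satisfies $\mathbf E(|Y_k-Y_k^*|\wedge1)=O(e^{-ck})$ with $c>0$. Then the conclusions of Theorem 2.2 hold with $m_n=\log n$.*

An example is $Y_k=(Y_{k-1}+\xi_k)/2$, where the $\xi_k$ are iid and uniform on $\{0,1\}$.

## 4. Proofs

In Sections 4.1 and 4.2, $C$ and the constants in $O(\cdot)$ are absolute. For a positive operator $B$ and a tensor $A$ of order at least one, we write
$$|A|_B=|(B^{1/2}\otimes I\otimes\dots\otimes I)A|.$$

### 4.1. Proof of Proposition 2.1

Replacing $V_1$ by $0$ moves $W$ by at most $1$ and $\Gamma_0$ by at most $3$. So we assume that $V_1=0$. Put $V_j=0$ for $j>N$, and $W_j=V_1+\dots+V_j$.

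**Step 1. Generating series.** A *series* is a formal expression $\phi(z)=\sum_{r\ge0}\langle\phi^{(r)},z^{\otimes r}\rangle$ whose coefficients are symmetric tensors, possibly random. An $H$-valued series has coefficients $\phi^{(r)}\in H\otimes H^{\otimes r}$, symmetric in the last $r$ factors. In particular $(\nabla\phi)^{(r-1)}=r\phi^{(r)}$. For a series, or a family $\phi=(\phi_j)$ of series, put
$$\|\phi\|_{s,q}=\sum_{r\ge0}s^r\max_j\|\phi_j^{(r)}\|_q .$$
We omit $q$ when $\phi$ is not random. Symmetrization is a contraction, so
$$\|\phi\chi\|_{s,q}\le\|\phi\|_{s,\infty}\|\chi\|_{s,q},\qquad\|\nabla\phi\|_{s,q}\le s^{-1}\|\phi\|_{2s,q}.\tag{4.1}$$
Inverses and logarithms of series close to $1$ are defined by the usual expansions.

Fix $\rho=1/100$ and define $t$ by $e^{2t}=1+\rho$. Let $w_j=e^{\langle z,V_j\rangle}$ and $D_j=w_j-1$, so that $\|D\|_{2t,\infty}\le\rho$. Put $h_j=1$ for $j\ge N$, and define backwards
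$$\lambda_j=\mathbf Eh_j,\qquad h_{j-1}=1+\lambda_j^{-1}\mathbf E_{j-1}(D_jh_j).\tag{4.2}$$
Every $h_j$ has constant term $1$, and $h_0=1$. Since $\rho(1+2\rho)/(1-2\rho)\le2\rho$, backward induction on the families $(h_j)_{j\ge i}$ gives $\|h-1\|_{2t,\infty}\le2\rho$ and $\|\lambda-1\|_{2t}\le2\rho$. Iterating (4.2),
$$h_j=\sum_{i\ge0}(\lambda_{j+1}\cdots\lambda_{j+i})^{-1}\,\mathbf E_j(D_{j+1}\cdots D_{j+i}).\tag{4.3}$$

Let $\varepsilon_j=\mathbf E_{j-1}h_j-\lambda_j$. This series has no constant term. By (4.2), and by (2.2) applied to each monomial in (4.3),
$$\mathbf E_{j-1}(w_jh_j)=\lambda_jh_{j-1}+\varepsilon_j,\qquad\|\varepsilon\|_{2t,1}\le\frac1N\sum_{i\ge1}\Big(\frac\rho{1-2\rho}\Big)^i\le\frac{2\rho}N.\tag{4.4}$$

Put $\Psi=\sum_{j=1}^N\log\lambda_j$. If the $\varepsilon_j$ vanished, $e^\Psi$ would be the Laplace transform of $W$. We have $\|\log\lambda\|_{2t}\le1$, hence $\|\Psi\|_{2t}\le N$. By (4.3), up to terms of degree at least three,
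$$\lambda_j=1+\tfrac12\mathbf E\langle z,V_{j+1}\rangle^2+\mathbf E\langle z,V_{j+1}\rangle\langle z,V_{j+2}\rangle.$$
Therefore $\Psi^{(0)}=0$, $\Psi^{(1)}=0$ and $2\Psi^{(2)}=\Gamma_0$.

**Step 2. The cumulants.** Let
$$g_j=\mathbf E_jV_{j+1},\qquad d_j=V_j+g_j-g_{j-1},\qquad\Gamma=\sum_{j=1}^N\mathbf E(d_j\otimes d_j),\qquad\bar\Gamma=\Gamma+I.$$
Since $\|\mathbf E_{j-1}g_j\|_1\le1/N$, the tensor $\mathbf Ed_j^{\otimes2}$ is within $2/N$ of $\mathbf E(V_j+g_j)^{\otimes2}-\mathbf Eg_{j-1}^{\otimes2}$. Summing, and using $g_0=g_N=0$, we get
$$|\Gamma-\Gamma_0|\le2,\qquad{\rm tr}\,\Gamma\le9N.\tag{4.5}$$

**Lemma 4.1.** *For $r\ge2$, $u\in H$ and symmetric $A\in H^{\otimes(r-1)}$,*
$$r\,|\langle\Psi^{(r)},u\otimes A\rangle|\le Ct^{-r}\,|u|_{\bar\Gamma}\,|A|_{\bar\Gamma}.$$

**Proof.** For a family $x=(x_j)_{j\le N}$ of random tensors in $H\otimes H^{\otimes r}$, define
$$\mathcal N_1(x)=\sup_{|u|_{\bar\Gamma}\le1}\Big(\sum_j\mathbf E|x_j(u,\cdot)|^2\Big)^{1/2},\qquad\mathcal N_2(x)=\sup_{|A|_{\bar\Gamma}\le1}\Big(\sum_j\mathbf E\langle x_j,A\rangle^2\Big)^{1/2}.$$
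Here $x_j(u,\cdot)$ is the contraction of the first factor with $u$, and $A$ need not be symmetric. If $A$ has higher order than $x_j$, let $A(x_j,\cdot)$ be the contraction of its leading factors with $x_j$. Expanding the other factors in an orthonormal basis gives
$$\sum_j\mathbf E|A(x_j,\cdot)|^2\le\mathcal N_2(x)^2\,|A|^2_{\bar\Gamma}.\tag{4.6}$$

Let $\mathcal N$ be either norm. Extend it to families of $H$-valued series by $\mathcal N(x)=\sum_rt^r\mathcal N(x^{(r)})$. Call a family *negligible* if $\|x\|_{t,\infty}\le C$ and $\|x\|_{t,1}\le C/N$, and write $\simeq$ for equality up to a negligible family. We use three facts.

(i) Conditional expectations and shifts of the index $j$ do not increase $\mathcal N$.

(ii) For a scalar family $\phi$, $\mathcal N(\phi x)\le\|\phi\|_{t,\infty}\mathcal N(x)$. This is immediate for $\mathcal N_1$, and follows from (4.6) for $\mathcal N_2$.

(iii) $\mathcal N((d_j))\le1$, by the definition of $\Gamma$. Also $\mathcal N(x)\le(N\|x\|_{t,1}\|x\|_{t,\infty})^{1/2}$, because $\bar\Gamma\ge I$. So $\mathcal N\le C$ on negligible families.

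Define
$$v_j=\lambda_j^{-1}\mathbf E(\nabla h_j-g_jh_j),\qquad y_j=\nabla h_j-(g_j+v_j)h_j,\qquad b_j=\nabla\log\lambda_j+v_{j-1}-v_j.$$
These families are bounded by $C$ for $\|\cdot\|_{t,\infty}$, and $v_j$, $b_j$ are not random. Moreover $\mathbf Ey_j=0$, and $y_j=0$ for $j=0$ and for $j\ge N$. We claim that
$$\mathcal N(y)+\mathcal N(b)\le C.\tag{4.7}$$

Differentiate the identity in (4.4) and use
$$V_jh_j+\nabla h_j=y_j+h_jd_j+(g_{j-1}+v_j)h_j.\tag{4.8}$$
The families $\varepsilon$ and $\nabla\varepsilon$ are negligible by (4.1) and (4.4). Hence
$$\lambda_j(y_{j-1}+b_jh_{j-1})\simeq\mathbf E_{j-1}y_j+\mathbf E_{j-1}(D_jy_j+w_jh_jd_j).\tag{4.9}$$
Taking expectations gives $\lambda_j\lambda_{j-1}b_j\simeq\mathbf E(D_jy_j+w_jh_jd_j)$, so that
$$\mathcal N(b)\le C+2\rho\,\mathcal N(y).$$
Put $x_j=y_{j-1}-\mathbf E_{j-1}y_j$. By (4.9),
$$x_j\simeq(1-\lambda_j)y_{j-1}-\lambda_jh_{j-1}b_j+\mathbf E_{j-1}(D_jy_j+w_jh_jd_j),$$
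and thus $\mathcal N(x)\le C+6\rho\,\mathcal N(y)$.

Next, apply $\mathbf E_{j-2}$ to (4.8), for $j\ge2$. By (2.2) and (4.3), the conditional expectations of $V_jh_j$, $\nabla h_j$ and $v_jh_j$ equal their expectations up to negligible families. Also
$$\mathbf E_{j-2}(g_{j-1}h_j)=\mathbf E_{j-2}\big(g_{j-1}(\lambda_j+\varepsilon_j)\big)\simeq\lambda_j\mathbf E_{j-2}V_j\simeq0 .$$
So $\mathbf E_{j-2}(y_j+h_jd_j)$ equals its expectation up to a negligible family. That is,
$$\mathbf E_{j-2}y_j\simeq\mathbf E(h_jd_j)-\mathbf E_{j-2}(h_jd_j).$$
By (i)–(iii), this family has $\mathcal N\le C$. Finally,
$$y_{j-1}=x_j+\mathbf E_{j-1}x_{j+1}+\mathbf E_{j-1}y_{j+1},$$
which gives $\mathcal N(y)\le C+12\rho\,\mathcal N(y)$. Since $\mathcal N(y)$ is finite by (iii), the claim (4.7) follows.

Now let
$$\eta_j=\langle z,V_j\rangle+\log h_j-\log h_{j-1}-\log\lambda_j,\qquad\chi_j=e^{\eta_j}-1.$$
The definitions give
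$$\nabla\eta_j=d_j+y_j/h_j-y_{j-1}/h_{j-1}-b_j,\qquad\nabla\chi_j=e^{\eta_j}\nabla\eta_j.$$
The series $\chi_j$ has no constant term. Hence (4.7) and (ii) imply
$$\mathcal N_1(\nabla\eta)\le C,\qquad\sum_{i\ge1}t^i\,\mathcal N_2(\chi^{(i)})\le C.\tag{4.10}$$

As $h_0=h_N=1$, we have $\sum_j\mathbf E\eta_j=-\Psi$. By (4.4), $\mathbf Ee^{\eta_j}=1+\mathbf E\big(\varepsilon_j/(\lambda_jh_{j-1})\big)$. Differentiating these two identities, we obtain
$$\Big\|\nabla\Psi-\sum_j\mathbf E(\chi_j\nabla\eta_j)\Big\|_t=\Big\|\sum_j\nabla\mathbf Ee^{\eta_j}\Big\|_t\le C.$$
Pair the coefficient of degree $r-1$ with $u\otimes A$. By the Cauchy–Schwarz inequality and (4.6),
$$r|\langle\Psi^{(r)},u\otimes A\rangle|\le\Big(Ct^{1-r}+\sum_{i=1}^{r-1}\mathcal N_2(\chi^{(i)})\,\mathcal N_1\big((\nabla\eta)^{(r-1-i)}\big)\Big)|u|_{\bar\Gamma}|A|_{\bar\Gamma}.$$
The lemma follows from (4.10). $\diamond$

**Step 3. A corrected law.** The series $e^\Psi$ need not be a Laplace transform, and its norm may be exponential in $N$. We build a bounded substitute for it.

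Let $\mathcal M$ be the set of series $\mu$ whose coefficient $\mu^{(r)}$ is a Borel measure on $H$ with values in the symmetric tensors of order $r$, and for which
$$\|\mu\|=\sum_rt^r|\mu^{(r)}|(H)<\infty.$$
Multiplying the series and convolving the measures makes $\mathcal M$ a commutative normed algebra. A nonrandom series $\phi$ is identified with $\phi\,\delta_0$. For a random series $\phi$ and a random vector $X$, the element $\mathbf E(\phi\,\delta_X)$ has norm at most $\|\phi\|_{t,1}$.

Let $J=8L^2$. Let $\mathcal C$ be the class of smooth functions with $|\nabla^rf|\le(t/2)^r$ for $0\le r\le J+1$. Put
$$\mu(f)=\sum_{r\le J}\int\langle\nabla^rf,d\mu^{(r)}\rangle,\qquad[\mu]=\sup\{|(\mu\mu')(f)|:\ f\in\mathcal C,\ \|\mu'\|\le1\}.$$
Then $[\,\cdot\,]$ is a seminorm, and $[\mu\mu']\le[\mu]\,\|\mu'\|$. If $V$ is a random vector with $|V|\le1$, then
$$\big[\mathbf E(\phi\,\delta_{X+V})-\mathbf E(\phi\,e^{\langle z,V\rangle}\delta_X)\big]\le2^{-J}\|\phi\|_{t,1}.\tag{4.11}$$
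Indeed, by integration it suffices to evaluate $\phi\,(\delta_{x+v}-e^{\langle z,v\rangle}\delta_x)$ on $f\in\mathcal C$, for fixed $x,v$ and for $\phi$ homogeneous of degree $r$. The value is $0$ if $r>J$. Otherwise it is a Taylor remainder, bounded by $|\phi^{(r)}|(t/2)^{J+1}\le2^{-J}t^r|\phi^{(r)}|$.

For $0\le k\le j\le N$, define
$$\pi_{k,j}=\lambda_k^{-1}\mathbf E(h_j\,\delta_{W_j-W_k}),\qquad\sigma_{k,j}=\lambda_k^{-1}\mathbf E(\varepsilon_j\,\delta_{W_{j-1}-W_k})\quad(k<j).$$
By downward induction on $k$, define
$$\nu_{k,j}=\pi_{k,j}-\sum_{i=k+1}^j\sigma_{k,i}\,\nu_{i,j}.\tag{4.12}$$
Thus $\nu_{j,j}=1$. Since $\|\pi_{k,j}\|\le3/2$ and $\sum_i\|\sigma_{k,i}\|\le1/4$, we have $\|\nu_{k,j}\|\le2$.

For $k<j$, the defects $\zeta_{k,j}=\nu_{k,j}-\lambda_j\nu_{k,j-1}$ satisfy
$$\zeta_{k,j}=(\pi_{k,j}-\lambda_j\pi_{k,j-1}-\sigma_{k,j})-\sum_{k<i<j}\sigma_{k,i}\,\zeta_{i,j}.\tag{4.13}$$
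By (4.11) and (4.4), the term in parentheses has seminorm at most $2^{1-J}$. Hence
$$[\zeta_{k,j}]\le\omega:=2^{2-J}.$$

**Lemma 4.2.** *Let $\mu_0=1$ and $\mu_1,\dots,\mu_N\in\mathcal M$. Assume that $\|\mu_j\|\le b$ and $[\mu_j-\lambda_j\mu_{j-1}]\le b\,\omega$ for all $j$. Then $[\mu_N-\nu_{0,N}]\le bN^{-4}$.*

**Proof.** Let $c_n$ be the maximum of $[\nu_{k,l}-\lambda_{k+1}\nu_{k+1,l}]$ over $0<l-k\le n$. Then $c_1\le\omega$. Consider any sequence satisfying the two inequalities of the lemma on an interval $[k,l]$ with $l-k\le n$. Summing the identities
$$\mu_j\nu_{j,l}-\mu_{j-1}\nu_{j-1,l}=(\mu_j-\lambda_j\mu_{j-1})\nu_{j,l}-\mu_{j-1}(\nu_{j-1,l}-\lambda_j\nu_{j,l}),$$
we get
$$[\mu_l-\mu_k\nu_{k,l}]\le bN(2\omega+c_n).\tag{4.14}$$

The sequence $\mu'_j=\nu_{k,j}-\lambda_{k+1}\nu_{k+1,j}$, $j\ge k+1$, satisfies these inequalities with $b=5$, and $[\mu'_{k+1}]\le\omega$. If $l-k\le2n$, we apply (4.14) to it on two consecutive intervals of length at most $n$. This gives
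$$c_{2n}\le4\omega+15N(2\omega+c_n).$$
So $2\omega+c_{2n}\le18N(2\omega+c_n)$, and $2\omega+c_N\le3\omega(18N)^L$. Since $4N\le2^L$ and $L\ge2$, one more use of (4.14) yields
$$[\mu_N-\nu_{0,N}]\le b\,2^{L^2+4L+2-J}\le b\,2^{-4L^2}\le bN^{-4}.\qquad\diamond$$

We draw two consequences. For $a\in[0,1]$, the vectors $aV_j$ satisfy (2.2), and their series are $\lambda_j(az)$. Let $\nu^a_{k,j}$ be their corrected laws, and put $\nu^a=\nu^a_{0,N}$. Note that $\nu^0=\delta_0$.

If $|a-a'|\le1/N$, then $\|\log\lambda_i(a'z)-\log\lambda_i(az)\|_t\le1/N$. Apply Lemma 4.2, for the vectors $a'V_j$, to $\mu_j=\nu^a_{0,j}\prod_{1\le i\le j}\lambda_i(a'z)/\lambda_i(az)$. We obtain
$$\big[\nu^{a'}-e^{\Psi(a'z)-\Psi(az)}\nu^a\big]\le CN^{-4}.\tag{4.15}$$

Next, using regular conditional distributions, let
$$\mu_j=\mathbf E_0(h_j\,\delta_{W_j})-\sum_{i=1}^j\mathbf E_0(\varepsilon_i\,\delta_{W_{i-1}})\,\nu_{i,j},\qquad\xi=\sum_{i=1}^N\sum_rt^r\,\mathbf E_0|\varepsilon_i^{(r)}|.$$
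Then $\mu_0=1$ and $\mathbf E\xi\le1$. The computation (4.13) shows that, almost surely, Lemma 4.2 applies with $b=2+2\xi$. Thus
$$\mathbf P_{W|\mathcal F_0}=\nu^1+\mu'+\mu'',\qquad[\mu']\le(2+2\xi)N^{-4},\qquad\|\mu''\|\le2\xi,\tag{4.16}$$
where $\mu''$ has no coefficient of degree zero.

**Step 4. Interpolation.** Let $Z$ have law ${\rm N}(0,\Gamma)$. We show that almost surely, for every $\Phi$ that is $1$-Lipschitz for $\|\cdot\|_{\mathcal U}$,
$$|\mathbf E_0\Phi(W)-\mathbf E\Phi(Z)|\le C(L^3+\xi).\tag{4.17}$$
We may assume $\Phi(0)=0$. Truncating $\Phi$ at $\pm N$ leaves $\Phi(W)$ unchanged and moves $\mathbf E\Phi(Z)$ by at most $\mathbf E|Z|^2/N\le9$. So we also assume $|\Phi|\le N$.

Put
$$\tau=4\sqrt{LJ}/t,\qquad B_a=(1-a^2)\Gamma+\tau^2I,\qquad\tilde f_a=\Phi*{\rm N}(0,B_a),\qquad f_a=\tilde f_a*{\rm N}(0,\tau^2I).$$
Since $|\nabla\Phi|\le1$, inequality (5.2) of the appendix gives
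$$|\nabla^r\tilde f_a|,\ |\nabla^rf_a|\le(t/2)^{r-1}\qquad(1\le r\le J+4).\tag{4.18}$$
In particular $f_a/(CN)\in\mathcal C$. Let $\varphi(a)=\nu^a(f_a)$. Convolution with ${\rm N}(0,2\tau^2I)$ moves $\Phi$ by at most $C\tau\sqrt L\le CL^2$. With (4.16) and (4.18), this gives
$$|\varphi(0)-\mathbf E\Phi(Z)|+|\varphi(1)-\mathbf E_0\Phi(W)|\le C(L^2+\xi).\tag{4.19}$$

Let $a'=a+N^{-3}\le1$, and let $Q$ be the series with coefficients $ra^{r-1}\Psi^{(r)}$. As $\|\Psi\|_{2t}\le N$, we have $\|Q\|_t\le N$ and
$$\big\|e^{\Psi(a'z)-\Psi(az)}-1-N^{-3}Q\big\|_t\le CN^{-4}.$$
Also $\partial_af_a=-a\langle\Gamma,\nabla^2f_a\rangle$. By (4.5) and (4.18), it follows that $|\nabla^r\partial_a^if_a|\le CN^i(t/2)^r$ for $i=1,2$ and $r\le J$. Hence (4.15) yields
$$N^3\big(\varphi(a')-\varphi(a)\big)=(Q\nu^a)(f_a)+\nu^a(\partial_af_a)+O(1).\tag{4.20}$$

Define
$$\tilde q_2=a\langle\Gamma_0-\Gamma,\nabla^2\tilde f_a\rangle,\qquad\tilde q_r=ra^{r-1}\langle\Psi^{(r)},\nabla^r\tilde f_a\rangle\quad(r\ge3),\qquad q_r=\tilde q_r*{\rm N}(0,\tau^2I).$$
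In $\nu^a(\partial_af_a)$, the coefficients of $\nu^a$ of degrees $J-1$ and $J$ contribute $O(N2^{-J})=O(1)$. So the right side of (4.20) equals
$$\sum_{r=2}^J\ \sum_{i\le J-r}\int\big\langle\nabla^iq_r,\,d(\nu^a)^{(i)}\big\rangle+O(1).$$
By (5.2), $|\nabla^iq_r|\le t^i\sup|\tilde q_r|$. Since $\|\nu^a\|\le2$, the double sum is at most $2\sum_r\sup|\tilde q_r|$ in absolute value.

By (4.5) and (4.18), $|\tilde q_2|\le2$. For $r\ge3$, observe that
$$\bar\Gamma\le\kappa(a)B_a,\qquad\text{where }\kappa(a)=\min\big(10N,(1-a)^{-1}\big),$$
and that the spectrum of $B_a$ lies in $[\tau^2,4^L\tau^2[$. Combine Lemma 4.1 with Lemma 5.1 of the appendix, and use $(r-1)!\le2J^{r-3}$ for $3\le r\le J$. We get
$$\sup|\tilde q_r|\le C\kappa(a)L^2\,r\,\Big(\frac{\sqrt{LJ}}{t\tau}\Big)^{r-3}=C\kappa(a)L^2\,r\,4^{3-r}.$$
Therefore $|\varphi(a')-\varphi(a)|\le CN^{-3}\kappa(a)L^2$. Summing over the grid of mesh $N^{-3}$,
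$$|\varphi(1)-\varphi(0)|\le CL^2\int_0^1\kappa(a)\,da\le CL^3.$$
Together with (4.19), this proves (4.17).

By Kantorovich–Rubinstein duality, $\mathbf E\,\mathcal W(\mathbf P_{W|\mathcal F_0},{\rm N}(0,\Gamma))\le CL^3$. Finally, couple $\Gamma^{1/2}G$ with $\Gamma'^{1/2}G$, where $G$ is standard Gaussian. This gives
$$\mathcal W\big({\rm N}(0,\Gamma),{\rm N}(0,\Gamma')\big)\le CL^{1/2}\|\Gamma^{1/2}-\Gamma'^{1/2}\|_{\rm op}\le CL^{1/2}\|\Gamma-\Gamma'\|^{1/2}_{\rm op}.$$
The proposition now follows from (4.5). $\diamond$

### 4.2. Proof of Theorem 2.3

Since $|\mathbf E(X_0\otimes X_k)|\le\theta(k)$, the series $\Sigma$ converges. Let $b=3m$, and let $N=2^{\ell-1}$ be the least power of $2$ with $N\ge n/m$. Then $N\le2n/m$. Put $U_j=(S_{jb}-S_{(j-1)b})/b$, so that $|U_j|\le1$. As $\theta$ is nonincreasing, (2.1) gives $\theta(b)\le m/(2n)\le1/N$.

Let $\Sigma_1=\mathbf E(U_1\otimes U_2)$ and $\Sigma_0=\mathbf E(U_1\otimes U_1)+\Sigma_1+\Sigma_1^{T}$. The full series of covariances of $(U_j)$ is $\Sigma/b$. Hence
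$$|\Sigma/b-\Sigma_0|\le\frac2b\sum_{k>b}\theta(k)\le\frac2N.\tag{4.21}$$

We now encode time. Let $E$ be a Euclidean space with an orthonormal basis $(\iota_I)$ indexed by the dyadic intervals $I$ of $\{1,\dots,N\}$. Put
$$e_j=\ell^{-1/2}\sum_{I\ni j}\iota_I,\qquad e_k^*=\ell^{1/2}\sum_{I\in\mathcal D_k}\iota_I,$$
where $\mathcal D_k$ is a partition of $\{1,\dots,k\}$ into at most $\ell$ dyadic intervals. Then $|e_j|=1$, $|e_k^*|\le\ell$ and $\langle e_j,e_k^*\rangle=\mathbf 1_{j\le k}$.

The vectors $V_j=e_j\otimes U_j\in E\otimes H$ satisfy (2.2) for the filtration $(\mathcal F_{jb})$, and their sum $W$ satisfies
$$\langle W,e_k^*\otimes u\rangle=\langle S_{kb},u\rangle/b.$$
Let $\Gamma'=\sum_je_je_j^T\otimes\Sigma/b$. This is the covariance that $W$ would have if the $X_i$ were iid with law ${\rm N}(0,\Sigma)$. With $e_{N+1}=0$ and $\Delta=\sum_{j\le N}e_j(e_{j+1}-e_j)^T$, we have
$$\Gamma_0-\Gamma'=\sum_je_je_j^T\otimes(\Sigma_0-\Sigma/b)+\Delta\otimes\Sigma_1+\Delta^T\otimes\Sigma_1^T.$$
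The entry $(I,I')$ of $\ell\Delta$ is
$$\mathbf 1_{I'}(\max I+1)-\mathbf 1_{I'}(\min I)=\mathbf 1_I(\min I'-1)-\mathbf 1_I(\max I').$$
So each row and each column of $\ell\Delta$ has absolute sum at most $2\ell$, and $\|\Delta\|_{\rm op}\le2$. With (4.21), $\|\Gamma_0-\Gamma'\|_{\rm op}\le6$.

Apply Proposition 2.1 to the directions $e_k^*\otimes u/\ell$, for $k\le N$ and $u\in\mathcal U$. It couples the conditional law of $(S_{kb})_{k\le N}$ given $\mathcal F_0$ with the law of the Gaussian walk at the times $kb$. The mean maximal error is at most $Cb\ell\log^3(2nM)$.

Within a block, $S_k$ moves by at most $b$. Since $\|\Sigma\|_{\rm op}\le5b$, the largest move of the Gaussian walk within a block, measured by $\|\cdot\|_{\mathcal U}$, has mean at most $Cb\log^{1/2}(2nM)$. Consider then the Kantorovich distance, for the cost $\max_{k\le n}\|x_k-y_k\|_{\mathcal U}$, between the conditional law of $(S_k)_{k\le n}$ and the law of the Gaussian walk. Its mean is at most $Cm\log^4(2nM)$.

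An optimal coupling can be chosen $\mathcal F_0$-measurably (Villani (2009, Corollary 5.22)). As in Rüschendorf (1985), we realize it from $(S_k)_{k\le n}$ and an auxiliary variable. The Gaussian walk so obtained has a nonrandom conditional law given $\mathcal F_0$, so it is independent of $\mathcal F_0$. $\diamond$

### 4.3. Proof of Theorem 2.2

From now on constants may depend on $d$ and on the mixing bound.

*Reduction to uniform marginals.* Add iid auxiliary variables $\zeta_i$ to the filtration. This does not change $\alpha(k)$ for $k\ge1$. Replace each coordinate $Y_{i,l}$ by
$$Y'_{i,l}=F_l(Y_{i,l}-)+\zeta_i\big(F_l(Y_{i,l})-F_l(Y_{i,l}-)\big).$$
This variable is uniform. Almost surely, for all $x$, $Y_{i,l}\le x$ if and only if $Y'_{i,l}\le F_l(x)$. So we may assume that the marginals are uniform on $]0,1]$.

*The Gaussian field.* Assumption (b) implies (a), so in both cases $\Lambda$ converges absolutely. A centered Gaussian field $G_1$ with covariance $\Lambda$ satisfies
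$$\mathbf E\big(G_1(s)-G_1(s')\big)^2\le C\sum_{k\ge1}\min(|s-s'|,k^{1-p})\le C|s-s'|^{(p-2)/(p-1)}.$$
By Kolmogorov's criterion, $G_1$ has a version that is Hölder of some order $\kappa>0$, with integrable Hölder norm. Choose $\ell$ of order $\log n$ such that $n2^{-\kappa\ell}\le1$.

*Encoding space.* Consider the boxes that are products of $d$ dyadic subintervals of $]0,1]$, with lengths in $\{1,\frac12,\dots,2^{1-\ell}\}$. Let $\phi(y)$ be the vector of their indicators at $y$. Then $|\phi(y)|^2=\ell^d$. Put
$$X_i=\frac{\phi(Y_i)-\mathbf E\phi(Y_i)}{2\ell^{d/2}}.$$
If $s$ lies on the grid of mesh $2^{1-\ell}$, then $]0,s]$ is a disjoint union of at most $\ell^d$ boxes. So $R(s,k)=2\ell^d\langle u_s,S_k\rangle$ with $|u_s|\le1$. There are at most $2^{\ell d}$ grid points.

*The projective coefficients.* We use the covariance inequality of Dehling and Philipp (1982), a consequence of Grothendieck's inequality. If $A$ and $B$ take values in the unit ball of a Hilbert space, and are measurable for two $\sigma$-algebras with strong mixing coefficient $\alpha$, then
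$$|\mathbf E\langle A,B\rangle-\langle\mathbf EA,\mathbf EB\rangle|\le10\,\alpha.$$
Take $B=X_{i_1}\otimes\dots\otimes X_{i_r}$, and let $A$ be the unit vector in the direction of $\mathbf E_0B-\mathbf EB$. This gives $\theta(k)\le10\,\alpha(k)$.

For large $n$, condition (2.1) therefore holds with $m=\lceil Cm_n\rceil$. Theorem 2.3 provides the values of a Kiefer process on the grid, with mean maximal error $O(m_n(\log n)^{d+4})$. We extend them to a Kiefer process by sampling from the conditional law with an auxiliary variable.

*Leaving the grid.* Let $s^-\le s\le s^+$ be the extreme corners of a grid cell containing $s$. By monotonicity, for $k\le n$,
$$R(s^-,k)-nd2^{1-\ell}\le R(s,k)\le R(s^+,k)+nd2^{1-\ell}.$$
The largest oscillation of the Kiefer process on a cell, up to time $n$, has mean at most $Cn2^{-\kappa\ell}\le C$. This proves item 1.

*The almost sure bound.* Perform the construction on each block $]2^j,2^{j+1}]$, with fresh auxiliary variables, and choose $G_1$ independently. The Gaussian fields of block $j$ are independent of the $\sigma$-algebra generated by $\mathcal F_{2^j}$ and the earlier auxiliary variables. All earlier Gaussian fields are measurable for this $\sigma$-algebra. So the $G_i$ are iid.

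Let $\Delta_j$ be the maximal error on block $j$, and let $a_j=m_{2^j}\,j^{d+6}$. By item 1, $\sum_{j\ge1}\mathbf E\Delta_j/a_j<\infty$. Kronecker's lemma gives $\sum_{i\le j}\Delta_i=o(a_j)$ almost surely, which proves item 2. $\diamond$

### 4.4. Proof of Corollary 3.3

After applying the Hölder maps $F_l$, we may assume uniform marginals and $\mathbf E|Y_k-Y_k^*|\le Ce^{-2c'k}$ for some $c'>0$. Then
$$\mathbf P(|Y_k-Y_k^*|>e^{-c'k})\le Ce^{-c'k}.$$

Strong mixing was used twice in Section 4.3. The first use concerned $\Lambda$. Here, for $|f|\le1$,
$$|{\rm Cov}(f(Y_0),\mathbf 1_{Y_k\le s})|\le\mathbf P(\mathbf 1_{Y_k\le s}\ne\mathbf 1_{Y_k^*\le s})\le Ce^{-c'k},$$
which gives the convergence of $\Lambda$ and the Hölder continuity of $G_1$.

The second use concerned $\theta$. The vector $Y_k$ lies within $e^{-c'k}$ of the boundary of its grid cell with probability at most $d2^\ell e^{-c'k}$. Hence
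$$\theta(m)\le2\sum_{k\ge m}\mathbf P\big(\phi(Y_k)\ne\phi(Y_k^*)\big)\le C2^\ell e^{-c'm}.$$
So (2.1) holds with $m$ of order $\log n$, and the rest of the proof is unchanged. $\diamond$

## 5. Appendix

Let $G$ be a standard Gaussian vector in $H$. For a symmetric tensor $A$ of order $r$, let $I_r(A)$ be the associated Hermite polynomial in $G$. We recall from Janson (1997) that, for $q\ge2$,
$$\mathbf E\big(f(G)I_r(A)\big)=\langle\mathbf E\nabla^rf(G),A\rangle,\qquad\|I_r(A)\|_q\le(q-1)^{r/2}\sqrt{r!}\,|A|.\tag{5.1}$$
The first formula is integration by parts, and the second is hypercontractivity. Applying them with $q=2$ to each coordinate of a bounded vector-valued $f$, and summing the squares, gives
$$\big|\nabla^r\big(f*{\rm N}(0,\tau^2I)\big)\big|\le\sqrt{r!}\,\tau^{-r}\sup|f|.\tag{5.2}$$

In the next lemma, one derivative is left on the Lipschitz function and the others are integrated by parts. The decomposition leaves on it, roughly, the derivative in the direction of smallest variance.

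**Lemma 5.1.** *Let $L\ge2$ be an integer with $M\le2^L$, and let $B$ be a symmetric operator with spectrum in $[\tau^2,4^L\tau^2[$. Let $T$ be a symmetric tensor of order $r\ge3$ such that*
$$|\langle T,u\otimes A\rangle|\le|u|_B\,|A|_B$$
*for all $u\in H$ and all symmetric $A$. If $\Phi$ is $1$-Lipschitz for $\|\cdot\|_{\mathcal U}$ and $f=\Phi*{\rm N}(0,B)$, then*
$$\sup|\langle T,\nabla^rf\rangle|\le4r\,L^{(r+1)/2}\sqrt{(r-1)!}\ \tau^{3-r}.$$

**Proof.** Let $P_s=\exp(-sB^{-1})$ and $O_s=B^{-1/2}P_s$. Write $T=-\int_0^\infty\partial_s(P_s^{\otimes r}T)\,ds$. By the symmetry of $T$ and of $\nabla^rf$,
$$\langle T,\nabla^rf\rangle=r\int_0^\infty\big\langle(B^{-1}P_s\otimes P_s^{\otimes(r-1)})T,\nabla^rf\big\rangle\,ds.$$
Integrate by parts in the last $r-1$ factors, using (5.1). This gives
$$\langle T,\nabla^rf(x)\rangle=\mathbf E\langle\nabla\Phi(x+B^{1/2}G),v\rangle.$$
Here the random vector $v$ is defined by $\langle v,u\rangle=I_{r-1}(A_u)$, where
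$$\langle A_u,A\rangle=r\int_0^\infty\big\langle T,\ B^{-1}P_su\otimes O_s^{\otimes(r-1)}A\big\rangle\,ds.$$
The Lipschitz property implies $|\langle T,\nabla^rf(x)\rangle|\le\mathbf E\|v\|_{\mathcal U}$.

For $|u|\le1$ and $|A|\le1$, we have $|B^{-1}P_su|_B\le\|O_s\|_{\rm op}$ and $|O_s^{\otimes(r-1)}A|_B\le\|O_s\|_{\rm op}^{r-2}$. Also $\|O_s\|_{\rm op}\le1/\tau$. Splitting the spectrum of $B$ at the points $\gamma_i=2^i\tau^2$, we get
$$\|O_s\|_{\rm op}^2\le\sum_{0\le i<2L}\gamma_i^{-1}e^{-s/\gamma_i}.$$
Consequently
$$|A_u|\le r\int_0^\infty\|O_s\|_{\rm op}^{r-1}\,ds\le2rL\,\tau^{3-r}.$$
Finally $\mathbf E\|v\|_{\mathcal U}\le M^{1/L}\max_{u\in\mathcal U}\|I_{r-1}(A_u)\|_L$, and (5.1) completes the proof. $\diamond$
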